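\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Question}[theorem]{Question}
\newtheorem{Answer}[theorem]{Answer}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\bb}{b_1^{(2)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{center}
{\Large\bfseries On Quasiconvexity, \(L^2\)-Homology, and \(T\)-Systems\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a homological criterion for quasiconvexity. In a torsion-free sofic
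hyperbolic group, a finitely generated subgroup is quasiconvex whenever its
non-commuting pairs are \(L^2\)-independent. The quasiconvexity constant is
linear in the number and the length of the generators. Under an analytic
zero-divisor hypothesis, we deduce that such a group \(G\) has finitely many
Nielsen classes of generating \(n\)-tuples for \(n\leq\bb(G)+2\). In
particular, Magnus's conjecture on one-relator presentations holds up to finite
ambiguity for torsion-free one-relator groups without Baumslag--Solitar
subgroups.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Ionin and Semidetnov \cite[Section~5]{IS26} constructed \(2\)-free one-relator
groups with arbitrarily many \(T\)-systems of minimal generating tuples. The
problem behind their examples is to understand in how many ways a group can be
generated economically. For hyperbolic groups, the obstacle to a finiteness
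theorem is that part of a generating tuple may generate a distorted subgroup.

The main result of this paper, Answer~\ref{ans:qc}, shows that first
\(L^2\)-homology detects distortion. Every non-quasiconvex finitely generated
subgroup of a torsion-free sofic hyperbolic group contains two non-commuting
elements that are \(L^2\)-dependent in the ambient group. No splitting,
hierarchy, or bound on the dimension of the group is assumed.

\subsection*{Motivation}

Two considerations lead to this result.

\begin{enumerate}
\item \(L^2\)-independence was introduced to bound ranks of intersections of
subgroups \cite{AJ22}, and it can often be verified by counting dimensions.
Quasiconvexity is a metric property, and it is usually hard to establish. An
implication from the first to the second turns dimension counts into geometry.

\item The uniqueness of minimal generating tuples fails even for very
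well-behaved one-relator groups. One would like a statement that replaces it,
and an explanation that does not depend on there being only one relator.
\end{enumerate}

\subsection*{Organization}

Every section poses one question and answers it. The questions are formulated
here, and the earlier work on each is described just before it.

\begin{itemize}
\item In Section~\ref{sec:qc}, we prove the quasiconvexity criterion.
\item In Section~\ref{sec:nielsen}, we extend Delzant's finiteness theorem from
pairs to tuples of size at most \(\bb(G)+2\).
\item In Section~\ref{sec:magnus}, we apply this to one-relator groups.
\end{itemize}

\medskip
We write \(\dim\) and \(\tr\) for the von Neumann dimension and trace
\cite{Luck02}, and \((u|v)_x\) for the Gromov product. A graph is
\(\delta\)-hyperbolic if
\((u|w)_x\geq\min\{(u|v)_x,(v|w)_x\}-\delta\) for all \(u,v,w,x\). We use two
standard facts about a torsion-free hyperbolic group
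\cite[Section~III.\(\Gamma\).3]{BH99}. Centralizers of nontrivial elements are
cyclic, and there is \(\tau>0\) such that \(d(y,g^my)\geq|m|\tau\) for every
\(g\neq1\), every \(m\in\Z\), and every vertex \(y\) of the Cayley graph.

\section{Quasiconvexity of \texorpdfstring{\(L^2\)}{L2}-independent subgroups}
\label{sec:qc}

Let \(G\) be an infinite group with a finite generating family \(S\). Let \(X\)
be its Cayley graph, with edge set \(E=G\times S\). Let
\(B\subseteq\ell^2(E)\) be the closed span of the finite cycles, and put
\(\Hh=B^\perp\). Then
\begin{equation}
\label{eq:dim}
\dim\Hh=|S|-\dim B=1+\bb(G).
\end{equation}
For \(g\in G\), let \(c(g)\in\Hh\) be the orthogonal projection of any edge
path from \(1\) to \(g\). Since \(c(gh)=c(g)+gc(h)\), the formula
\[
g\ast\xi=c(g)+g\xi
\]
defines an action of \(G\) on \(\Hh\) by affine isometries.

A tuple \((a_1,\ldots,a_k)\) in \(G\) is \emph{\(L^2\)-independent} if the
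bounded \(G\)-equivariant operator
\[
T\colon\ell^2(G)^k\longrightarrow\Hh,\qquad e_i\longmapsto c(a_i),
\]
is injective. This does not depend on \(S\). Such a tuple is a free basis of
the subgroup that it generates, because a shortest relation would give a
nonzero vector in \(\ker T\). For free subgroups, this is the notion of
Antol\'in and Jaikin-Zapirain \cite{AJ22}.

Magnus subgroups of torsion-free one-relator groups are \(L^2\)-independent
\cite{KL23}. Linton proved that they are quasiconvex when the group is
hyperbolic \cite{Lin22}, and Kharlampovich and Miasnikov proved a relative
version \cite{KM26}. Linton also showed that finitely generated mapping tori
of free groups are locally relatively quasiconvex \cite{Lin25}. These proofs
use splittings over free groups.

\begin{Question}
Does an \(L^2\)-independent tuple in a hyperbolic group generate a quasiconvex
subgroup?
\end{Question}

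\begin{Answer}
\label{ans:qc}
Yes, if the group is torsion-free and sofic. More precisely, let \(G\) be a
torsion-free sofic hyperbolic group. There is a constant \(C=C(G,S)\) with the
following property. Let \(A\) be generated by elements \(a_1,\ldots,a_k\) of
length at most \(L\), where \(k,L\geq1\). Suppose that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item the tuple \((a_1,\ldots,a_k)\) is \(L^2\)-independent in \(G\), or
\item every non-commuting pair of elements of \(A\) is \(L^2\)-independent in
\(G\).
\end{enumerate}
Then \(A\) is \(C(k+L)\)-quasiconvex in \(X\). In particular, if all
non-commuting pairs in \(G\) are \(L^2\)-independent, then \(G\) is locally
quasiconvex.
\end{Answer}

\subsection{Solution}

The argument consists of three steps.
\begin{enumerate}
\item An integrality argument gives a Margulis lemma for the action on
\(\Hh\): no point is almost fixed by an \(L^2\)-independent pair.
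\item We construct an \(A\)-equivariant map \(f\colon G\to\Hh\) whose energy on
\(A\backslash X\) is at most \(k\).
\item If a geodesic with endpoints in \(A\) travels far from \(A\), then \(f\)
is almost constant along most geodesics leading back from one of its points.
By the Margulis lemma, the endpoints of these geodesics lie in a few orbits of
one cyclic group. There are too many endpoints for this to happen.
\end{enumerate}
The idea that \(\ell^2\)-cocycles constrain subgroups goes back to Peterson and
Thom \cite{PT11}. Here we need a uniform estimate, and it comes from
determinants.

Let \(F\) be a bounded equivariant operator between Hilbert \(G\)-modules of
finite dimension. Let \(\nu\) be the spectral measure of \(|F|\) with respect
to the trace. The \emph{Fuglede--Kadison determinant} of \(F\) is
\[
\det F=\exp\int_{(0,\infty)}\log t\,d\nu(t).
\]
Thus the kernel of \(F\) is ignored.

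\begin{proposition}
\label{prop:det}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\det F=\det F^*=\det(F^*F)^{1/2}\).
\item If \(F=\left(\begin{smallmatrix}F_1&F_3\\0&F_2\end{smallmatrix}\right)\),
where \(F_1\) has dense image and \(F_2\) is injective, then
\(\det F=\det F_1\det F_2\).
\item If \(F\) is injective and its domain has dimension \(1\), then
\((\det F)^2\leq\tr(F^*F)\leq\|F\|^2\).
\item If \(G\) is sofic and \(F\) is given by a matrix over \(\Z G\), then
\(\det F\geq1\).
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) and (ii), see \cite[Theorem~3.14 and Lemma~3.15]{Luck02}. In (iii),
\(\nu\) is a probability measure on \((0,\infty)\), and Jensen's inequality
applies. Item~(iv) is a theorem of Elek and Szab\'o \cite{ES05}.
\end{proof}

Soficity enters the paper only through (iv). From now until the end of the
section, \(G\) is as in Answer~\ref{ans:qc}.

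\begin{lemma}
\label{lem:margulis}
There is \(\mu=\mu(G,S)>0\) such that every \(L^2\)-independent pair \((a,b)\)
and every \(\xi\in\Hh\) satisfy
\[
\|a\ast\xi-\xi\|^2+\|b\ast\xi-\xi\|^2\geq\mu^2.
\]
\end{lemma}

\begin{proof}
Fix a finite presentation of \(G\) on \(S\), with \(m\) relators. Its boundary
operator \(\partial\colon\ell^2(G)^m\to\ell^2(E)\) has dense image in \(B\),
and \(1\leq\det\partial<\infty\). Put
\[
\mu=\bigl(\sqrt8\,\det\partial\bigr)^{-1}.
\]

Let \(J\colon\ell^2(G)^2\to\ell^2(E)\) send \(e_1,e_2\) to edge paths from
\(1\) to \(a,b\). The operator \(T\) of the pair is \(J\) followed by the
projection to \(\Hh\). Define
\[
\kappa\colon\ell^2(G)^2\longrightarrow\ell^2(G),\qquad
e_1\longmapsto a-1,\quad e_2\longmapsto b-1.
\]
Since \(a\) has infinite order, \(\kappa\) has dense image. Hence
\(N=\ker\kappa\) and \(N^\perp\) both have dimension \(1\), and
\(\det\kappa\leq\|\kappa\|\leq\sqrt8\). We claim that
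\begin{equation}
\label{eq:det}
\det(T|_N)\geq\mu.
\end{equation}

The operator \(T|_N\) is not a matrix over \(\Z G\), so we place it inside one.
On \(\ell^2(G)^m\oplus\ell^2(G)^2\), define
\[
M(u,v)=\partial u+Jv,\qquad \Lambda(u,v)=\kappa v,
\qquad\text{and put}\qquad
K=\begin{pmatrix}M^*M&\Lambda^*\\ \Lambda&0\end{pmatrix}.
\]
Then \(K\) is a self-adjoint matrix over \(\Z G\), acting on
\(\ell^2(G)^{m+2}\oplus\ell^2(G)\). Put \(W=(\ker\partial)^\perp\oplus N\).
With respect to the decomposition \(\ell^2(E)=B\oplus\Hh\), the operator
\(M|_W\) is upper triangular, with diagonal entries \(\partial\) and \(T|_N\).
Both are injective on the indicated summands. Therefore \(M|_W\) is injective,
and
\[
\det(M|_W)=\det\partial\cdot\det(T|_N).
\]

The operator \(K\) vanishes on \(\ker\partial\) and preserves its orthogonal
complement. Decompose this complement as \(\ell^2(G)\oplus W\oplus N^\perp\) in
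the domain and as \(N^\perp\oplus W\oplus\ell^2(G)\) in the target. Since
\(\Lambda\) vanishes on \(W\), the operator becomes
\[
\begin{pmatrix}
\kappa^*&*&*\\
0&(M|_W)^*(M|_W)&*\\
0&0&\kappa|_{N^\perp}
\end{pmatrix}.
\]
Each diagonal entry is injective and has dense image.
Proposition~\ref{prop:det} now gives
\[
1\leq\det K=\bigl(\det\kappa\cdot\det\partial\cdot\det(T|_N)\bigr)^2,
\]
and \eqref{eq:det} follows.

By continuity, it is enough to prove the lemma when \(\xi\) is the projection
of a finite chain. Then \(g\mapsto g\xi\) extends to a bounded equivariant
operator \(R_\xi\colon\ell^2(G)\to\Hh\). The operator \(T_\xi=T+R_\xi\kappa\)
sends \(e_1,e_2\) to \(a\ast\xi-\xi\) and \(b\ast\xi-\xi\), and it agrees with
\(T\) on \(N\). By Proposition~\ref{prop:det}(iii),
\[
\mu^2\leq\tr\bigl((T_\xi|_N)^*(T_\xi|_N)\bigr)
\leq\tr(T_\xi^*T_\xi)
=\|a\ast\xi-\xi\|^2+\|b\ast\xi-\xi\|^2.\qedhere
\]
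\end{proof}

We next construct the map of finite energy. This requires no hypothesis on the
subgroup.

\begin{lemma}
\label{lem:energy}
Let \(A=\langle a_1,\ldots,a_k\rangle\leq G\). There are a map
\(f\colon G\to\Hh\) and an \(A\)-invariant function
\(w\colon G\to[0,\infty)\) such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(f(ay)=a\ast f(y)\) for all \(a\in A\) and \(y\in G\);
\item \(\|f(y')-f(y)\|\leq w(y)\) whenever \(y\) and \(y'\) are adjacent;
\item \(\sum_{Ay\in A\backslash G}w(y)^2\leq2k\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(V\subseteq\Hh\) be the closure of \(T(\ell^2(A)^k)\), where \(T\) is the
operator of the tuple \((a_1,\ldots,a_k)\). The subspace \(V\) is
\(A\)-invariant, and the cocycle identity shows that it contains \(c(A)\). Let
\(P\colon\ell^2(E)\to V\) be the orthogonal projection, and put
\(f(y)=Pc(y)\). Since \(P\) commutes with \(A\), item~(i) holds.

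If \(e\) is an edge from \(y\) to \(y'\), then \(f(y')-f(y)=P1_e\). Let
\(w(y)\) be the maximum of \(\|P1_e\|\) over the edges at \(y\). This
gives~(ii).

By polar decomposition, \(P=UU^*\) for an \(A\)-equivariant partial isometry
\(U\colon\ell^2(A)^k\to\ell^2(E)\). Since \(A\) acts freely on \(E\),
\[
\sum_{e\in A\backslash E}\|P1_e\|^2
=\sum_{e\in A\backslash E}\sum_{a\in A}\sum_{i=1}^k
|\langle1_e,aUe_i\rangle|^2
=\sum_{i=1}^k\|Ue_i\|^2\leq k.
\]
Each orbit of edges meets at most two orbits of vertices, which proves~(iii).
\end{proof}

Suppose that \(X\) is \(\delta\)-hyperbolic, and fix \(\varepsilon>0\) with
\(e^\varepsilon\leq2\) and \(e^{2\varepsilon\delta}\leq2\). The next lemma is a
discrete form of the fact that a curve in a visual metric has dimension at
least one. It uses the standard chain construction of such metrics
\cite[Chapter~7]{GH90}.

\begin{lemma}
\label{lem:random}
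Let \(\gamma\) be an edge path from \(p\) to \(q\neq p\), and let \(x\) be a
vertex on a geodesic \([p,q]\). There are a random vertex \(u\) of \(\gamma\)
and a geodesic \([x,u]\) such that every vertex \(y\) satisfies
\[
\mathbb P\bigl(y\in[x,u]\bigr)\leq12\,e^{-\varepsilon d(x,y)}.
\]
\end{lemma}

\begin{proof}
Put \(\rho(u,v)=e^{-\varepsilon(u|v)_x}\). By hyperbolicity,
\(\rho(u_0,u_3)\leq2\max_{1\leq i\leq3}\rho(u_{i-1},u_i)\). It follows by
induction on \(n\geq1\) that
\[
\rho(u_0,u_n)\leq2\sum_{i=1}^n\rho(u_{i-1},u_i).
\]
Indeed, one can remove a single step from the chain so that each of the two
remaining parts carries at most half of the sum.

Let \(h(v)\) be the infimum of these sums over all chains of vertices from
\(p\) to \(v\), with \(h(p)=0\). Then \(|h(v)-h(v')|\leq\rho(v,v')\). Moreover,
\(h(q)\geq1/2\), because \((p|q)_x=0\).

Choose \(t\) uniformly in \((0,1/2]\). Let \(u\) be the first vertex of
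\(\gamma\) with \(h(u)\geq t\), let \(u'\) be its predecessor, and fix any
geodesic \([x,u]\). Suppose that \(y\in[x,u]\) and \(d(x,y)=r\). Then
\((y|u)_x=r\) and \((u|u')_x\geq r-1\). Since \(h(u')<t\leq h(u)\),
\[
|h(y)-t|\leq\rho(y,u)+\rho(u,u')\leq3e^{-\varepsilon r}.
\]
For fixed \(y\), this has probability at most \(12e^{-\varepsilon r}\).
\end{proof}

\begin{lemma}
\label{lem:pairs}
In Answer~\ref{ans:qc}, condition \textup{(a)} implies condition \textup{(b)}.
\end{lemma}

\begin{proof}
Under (a), the group \(A\) is free on \(a_1,\ldots,a_k\). Jaikin-Zapirain
proved that a finitely generated subgroup of a free group is
\(L^2\)-independent in that free group if it lies in no subgroup of smaller
rank \cite[Corollary~1.2]{JZ24}. This applies to
\(\langle a,b\rangle\leq A\) whenever \(a\) and \(b\) do not commute. Thus the
\(2\times k\) matrix \(J_0\) of Fox derivatives of \(a,b\) with respect to
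\(a_1,\ldots,a_k\) acts injectively on \(\ell^2(A)^2\), and hence on
\(\ell^2(G)^2\). The operator of the pair \((a,b)\) is \(J_0\) followed by the
operator of \((a_1,\ldots,a_k)\). It is therefore injective.
\end{proof}

\begin{proof}[Proof of Answer~\ref{ans:qc}]
By Lemma~\ref{lem:pairs}, we may assume~(b). Let \(f\) and \(w\) be given by
Lemma~\ref{lem:energy}. For a vertex \(x\), put
\[
\Sigma_x=\{y\in G:\|f(y)-f(x)\|<\mu/4\}.
\]
If \(a\in A\) and both \(y\) and \(ay\) lie in \(\Sigma_x\), then
\(\|a\ast f(x)-f(x)\|<\mu/2\). By Lemma~\ref{lem:margulis} and (b), any two
such elements \(a\) commute. Hence they all lie in one cyclic subgroup. It
follows that, for every \(r\geq0\),
\begin{equation}
\label{eq:count}
\text{each \(A\)-orbit contains at most \(n_r=1+2r/\tau\) points of
\(\Sigma_x\) at distance \(r\) from \(x\).}
\end{equation}

Let \(Y\) be the union of the \(A\)-translates of geodesics
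\([1,a_1],\ldots,[1,a_k]\). It is a connected subgraph containing \(A\), it
lies in the \(L\)-neighbourhood of \(A\), and it has at most \(kL\) orbits of
vertices. Call \(d(y,Y)\) the \emph{depth} of \(y\). Suppose that a geodesic
\([p,q]\), with \(p,q\in A\), contains a vertex of depth \(R\geq1\). We must
bound \(R\).

Let \(W_i\) be the sum of \(w(y)^2\) over the \(A\)-orbits of depth \(i\), so
that \(\sum_iW_i\leq2k\). For an integer \(j\), put
\[
\Phi(j)=\sum_{r\geq0}
\Bigl(12e^{-\varepsilon r}n_r\sum_{|i-j|\leq r}W_i\Bigr)^{1/2}.
\]
The interval \((R/2,R]\) contains at least \(R/2\) integers. The average of
\(\sum_{|i-j|\leq r}W_i\) over these integers \(j\) is at most \(4k(2r+1)/R\).
By concavity of the square root, one of them satisfies
\[
\Phi(j)\leq C_1\sqrt{k/R},
\qquad\text{where}\qquad
C_1=\sum_{r\geq0}\bigl(48(2r+1)n_re^{-\varepsilon r}\bigr)^{1/2}<\infty.
\]
Choose a vertex \(x\in[p,q]\) of depth \(j\). Apply Lemma~\ref{lem:random} to
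\(x\) and to a path from \(p\) to \(q\) inside \(Y\). This gives a random
vertex \(u\in Y\). Write \(\pi(y)=\mathbb P(y\in[x,u])\).

We first show that \(u\) is likely to lie in \(\Sigma_x\). Consider the random
variable
\[
Z=\sum_{y\in[x,u]\cap\Sigma_x}w(y).
\]
If \(u\notin\Sigma_x\), follow \([x,u]\) until it first leaves \(\Sigma_x\).
Lemma~\ref{lem:energy}(ii) then gives \(Z\geq\mu/4\). Let \(\Sigma_{x,r}\) be
the set of points of \(\Sigma_x\) at distance \(r\) from \(x\). A geodesic from
\(x\) contains at most one such point, so
\[
\sum_{y\in\Sigma_{x,r}}\pi(y)^2
\leq\max_{y\in\Sigma_{x,r}}\pi(y)\leq12e^{-\varepsilon r}.
\]
The points of \(\Sigma_{x,r}\) have depth between \(j-r\) and \(j+r\), so
\eqref{eq:count} gives
\[
\sum_{y\in\Sigma_{x,r}}w(y)^2\leq n_r\sum_{|i-j|\leq r}W_i.
\]
By the Cauchy--Schwarz inequality, \(\mathbb EZ\leq\Phi(j)\). Markov's
inequality yields
\begin{equation}
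\label{eq:out}
\mathbb P(u\notin\Sigma_x)\leq4C_1\mu^{-1}\sqrt{k/R}.
\end{equation}

On the other hand, \(u\) is at distance at least \(j>R/2\) from \(x\). By
\eqref{eq:count}, the set \(\Sigma_{x,r}\cap Y\) has at most \(kLn_r\) points.
Therefore
\begin{equation}
\label{eq:in}
\mathbb P(u\in\Sigma_x)
\leq\sum_{r>R/2}12kLn_re^{-\varepsilon r}
\leq C_2kLe^{-\varepsilon R/4},
\qquad
C_2=\sum_{r\geq0}12n_re^{-\varepsilon r/2}.
\end{equation}
One of the probabilities in \eqref{eq:out} and \eqref{eq:in} is at least
\(1/2\). Hence
\[
R\leq\max\bigl\{64C_1^2\mu^{-2}k,\ 4\varepsilon^{-1}\log(2C_2kL)\bigr\}.
\]
The constants \(C_1,C_2,\mu,\varepsilon\) depend only on \(G\) and \(S\). Since
\(Y\) lies in the \(L\)-neighbourhood of \(A\), the assertion follows.
\end{proof}

As a first application, we add quasiconvexity to the Freiheitssatz of Wilson
\cite{Wil04} and its \(L^2\)-version \cite{PT11}. For a torsion-free group, the
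\emph{strong Atiyah conjecture} asserts that every matrix over \(\Z G\) has
integral von Neumann rank. It holds for torsion-free virtually compact special
groups \cite{Sch14} and for locally indicable groups \cite{JL20}.

\begin{corollary}
Let \(G\) be a nontrivial torsion-free sofic hyperbolic group satisfying the
strong Atiyah conjecture. Every finite generating set of \(G\) contains
\(1+\bb(G)\) elements that form a free basis of a quasiconvex subgroup.
\end{corollary}

\begin{proof}
Take a maximal \(L^2\)-independent subtuple, of size \(k\). Adding any other
generator increases the dimension of the closed image of \(T\) by an integer
smaller than \(1\). Hence that closed image is \(\Hh\), and \(k=1+\bb(G)\) by
\eqref{eq:dim}. Apply Answer~\ref{ans:qc}.
\end{proof}

\section{Nielsen classes in hyperbolic groups}
\label{sec:nielsen}

Generating \(n\)-tuples of \(G\) correspond to epimorphisms \(F_n\to G\). Their
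orbits under \(\Aut(F_n)\) are the \emph{Nielsen classes}, and their orbits
under \(\Aut(F_n)\times\Aut(G)\) are the \emph{\(T\)-systems}.

Delzant proved that a torsion-free hyperbolic group has finitely many Nielsen
classes of generating pairs \cite{Del91}. Kapovich and Weidmann obtained
finiteness for tuples of every size in torsion-free hyperbolic groups that are
locally quasiconvex \cite{KW04} or Kleinian \cite{KW05}. In both settings, all
distorted subgroups are understood.

\begin{Question}
Does Delzant's theorem extend to longer tuples in groups whose distorted
subgroups are not classified?
\end{Question}

We use the following hypothesis, which is a consequence of the strong Atiyah
conjecture for torsion-free groups.
\begin{equation}
\tag{Z}
\label{eq:Z}
\text{Every nonzero element of \(\Z G\) acts injectively on \(\ell^2(G)\).}
\end{equation}

\begin{Answer}
\label{ans:nielsen}
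Yes. Let \(G\) be a torsion-free sofic hyperbolic group satisfying
\eqref{eq:Z}. If \(n\leq\bb(G)+2\), then \(G\) has finitely many Nielsen
classes of generating \(n\)-tuples.
\end{Answer}

In particular, this applies to all torsion-free hyperbolic groups that are
virtually compact special.

\subsection{Solution}

We begin with a Freiheitssatz that holds for every short generating tuple.

\begin{lemma}
\label{lem:freiheit}
Let \(G\) be a torsion-free one-ended group satisfying \eqref{eq:Z}. If
\((x_1,\ldots,x_n)\) generates \(G\) and \(n\leq\bb(G)+2\), then
\((x_1,\ldots,x_{n-1})\) is \(L^2\)-independent.
\end{lemma}

\begin{proof}
Take the given tuple as \(S\), so that \(\ell^2(E)=\ell^2(G)^n\). By
\eqref{eq:dim}, \(\dim B\leq1\).

Some finite integral cycle has a nonzero last coordinate \(\sigma\in\Z G\).
Otherwise the \(x_n\)-edge at \(1\) would lie on no simple cycle. Then
\(x_n\neq1\), and this edge would separate the negative powers of \(x_n\) from
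the positive ones. This is impossible in a one-ended group.

The image of the last-coordinate projection \(B\to\ell^2(G)\) contains
\(\mathbb CG\sigma\). By \eqref{eq:Z}, its closure has dimension \(1\). Hence
the kernel of this projection has dimension \(0\), that is,
\(B\cap\ell^2(G)^{n-1}=0\). This intersection is the kernel of the operator of
\((x_1,\ldots,x_{n-1})\).
\end{proof}

The next statement is essentially due to Kapovich and Weidmann
\cite{KW04,KW05}. We prove the form that we need, using shortest carrier graphs
as in Souto \cite{Sou08}.

\begin{proposition}
\label{prop:carrier}
Let \(G\) be a torsion-free hyperbolic group that is not free, and let
\(n\geq2\). Suppose that every proper subtuple of every generating \(n\)-tuple
is a free basis of a quasiconvex subgroup. Then \(G\) has finitely many Nielsen
classes of generating \(n\)-tuples.
\end{proposition}

\begin{proof}
A \emph{carrier graph} is a finite connected graph \(\Gamma\) of rank \(n\)
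whose oriented edges are labelled by elements of \(G\), so that the labels
define an epimorphism \(\pi_1\Gamma\to G\). It determines a Nielsen class,
because conjugating a generating tuple does not change its class. Every class
arises in this way. The \emph{length} of \(\Gamma\) is the sum of the word
lengths of its labels.

The class is preserved by subdividing an edge, by removing a vertex of valence
one or two, and by sliding an end of an edge along a path that avoids that
edge. In each class, choose a graph of least length. We may assume that all
its vertices have valence at least three, so that it has at most \(3n-3\)
edges.

Suppose that there are infinitely many classes. We obtain a sequence of these
graphs, with a common underlying graph \(\Gamma\), in which every edge is
either \emph{short}, with constant label, or \emph{long}, with length tending
to infinity. At least one edge is long. We work with a sufficiently late term
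of the sequence. The constants below do not depend on that term.

Map the universal cover of \(\Gamma\) equivariantly to \(X\), sending edges to
geodesics. Removing the open long edges cuts the cover into \emph{pieces}. The
stabilizer of a piece is a proper free factor of \(\pi_1\Gamma\). By
hypothesis, it maps isomorphically onto a quasiconvex subgroup. Since the short
labels are constant, the image \(Q\subseteq G\) of the vertex set of a piece is
quasiconvex with a uniform constant.

Divide each long edge into two \emph{arms} at a vertex of \(X\) nearest to its
middle, equivariantly. Let \([v,m]\) be an arm starting at \(v\in Q\). Sliding
inside the piece cannot shorten the edge, so \(v\) is a point of \(Q\) nearest
to every point of the arm. By quasiconvexity, there is a constant \(D_1\) such
that \((m|q)_v\leq D_1\) for all \(q\in Q\). We claim that there is a constant
\(D_2\) such that every other arm \([v',m']\) at the same piece satisfies
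\begin{equation}
\label{eq:arms}
(m|m')_v\leq D_2.
\end{equation}

If \(d(v,v')>2D_1+\delta\), then
\((v'|m')_v=d(v,v')-(v|m')_{v'}>D_1+\delta\). Since \((m|v')_v\leq D_1\),
hyperbolicity gives \((m|m')_v\leq D_1+\delta\).

Assume now that \(d(v,v')\leq2D_1+\delta\). Let \(z,z'\) be the points of the
two arms at distance \(s\) from \(v,v'\). There is a constant \(D\), independent
of \(s\), such that \(d(z,z')\leq D\) whenever \((m|m')_v\) is large enough in
terms of \(s\). We show that \(d(z,z')\leq D\) is impossible for a large fixed
\(s\). There are two cases.
\begin{itemize}
\item The arms project to different arms of \(\Gamma\). Subdivide at \(z\) and
\(z'\). Slide the end \(v'\) of \([v',z']\) through the piece to \(v\), and
then along the first arm to \(z\). This replaces an edge of length \(s\) by an
edge of length at most \(D\). For \(s>D\), it contradicts minimality.

\item The arms project to the same arm. Then \(v'=hv\) and \(z'=hz\), where
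\(h\neq1\) is the image of an element of the stabilizer of the piece. The
element \(v^{-1}hv\) has bounded length, so it takes finitely many values. The
set \(\{y\in G:d(y,hy)\leq D\}\) is a finite union of cosets of the centralizer
of \(h\), which contains \(\langle h\rangle\) with finite index. Hence this set
lies within a uniformly bounded distance of \(\langle h\rangle v\subseteq Q\).
Since \(d(z,Q)=s\), this bounds \(s\).
\end{itemize}
This proves \eqref{eq:arms}.

Let \(1\neq g\in\pi_1\Gamma\). If \(g\) stabilizes a piece, its image in \(G\)
is nontrivial. Otherwise its axis crosses a bi-infinite sequence of long edges
\([u_i,v_i]\), with division points \(m_i\). By \eqref{eq:arms},
\[
(v_i|m_{i+1})_{m_i}\geq d(m_i,v_i)-D_2,\qquad
(u_i|m_{i-1})_{m_i}\geq d(m_i,u_i)-D_2.
\]
Both right-hand sides are as large as we wish, while \((u_i|v_i)_{m_i}=0\).
Thus the distances \(d(m_i,m_{i+1})\) are large, and
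\((m_{i-1}|m_{i+1})_{m_i}\leq2\delta\). By the local-to-global principle for
broken geodesics \cite[Chapter~5]{GH90}, the points \(m_i\) are pairwise
distinct in \(X\). Since \(g\) shifts this sequence, its image in \(G\) is
nontrivial. Therefore \(\pi_1\Gamma\to G\) is an isomorphism, although \(G\) is
not free. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Answer~\ref{ans:nielsen}]
Suppose first that \(G\) is one-ended. By Lemma~\ref{lem:freiheit}, every
proper subtuple of a generating \(n\)-tuple is \(L^2\)-independent. By
Answer~\ref{ans:qc}, it is a free basis of a quasiconvex subgroup.
Proposition~\ref{prop:carrier} completes this case.

In general, we may assume that \(G\neq1\) and write \(G=G_1*\cdots*G_s\), where
each factor is infinite cyclic or one-ended. The factors are torsion-free,
sofic, and hyperbolic, and they satisfy \eqref{eq:Z}. By Grushko's theorem,
every generating \(n\)-tuple is Nielsen equivalent to a concatenation of
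generating \(n_i\)-tuples of the \(G_i\). The quantity \(1+\bb\) is additive
under free products of infinite groups, so
\[
\sum_{i=1}^s\bigl(n_i-1-\bb(G_i)\bigr)=n-1-\bb(G)\leq1.
\]
Each summand is nonnegative by \eqref{eq:dim}. Hence \(n_i\leq\bb(G_i)+2\), and
the first case applies to the one-ended factors. An infinite cyclic group has
one Nielsen class of generating tuples of each size.
\end{proof}

\section{Magnus's conjecture up to finite ambiguity}
\label{sec:magnus}

Magnus conjectured that \(F_n/\langle\!\langle r\rangle\!\rangle\) determines
\(r\) up to inversion and \(\Aut(F_n)\); see \cite{MKS76,LNB25}. The conjecture
is false. Brunner even found a group with infinitely many inequivalent
one-relator presentations \cite{Bru76}. His group contains a Baumslag--Solitar
subgroup. The examples of \cite{IS26} contain no such subgroups, and they show
that the number of inequivalent presentations still cannot be bounded in terms
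of \(n\).

Finiteness of the number of Nielsen classes was known for torsion-free
hyperbolic one-relator groups in two cases. For \(n=2\), it is Delzant's
theorem. For relators of primitivity rank at least three, it follows from
\cite{KW04} and Linton's local quasiconvexity theorem \cite{Lin25}. In the
remaining case, the group is not locally quasiconvex \cite{Lin25}.

\begin{Question}
Does a torsion-free one-relator group without Baumslag--Solitar subgroups have
finitely many \(T\)-systems of minimal generating tuples?
\end{Question}

\begin{Answer}
\label{ans:magnus}
Yes. Let \(G=F_n/\langle\!\langle r\rangle\!\rangle\) be torsion-free, and
suppose that it has no Baumslag--Solitar subgroup. Then the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every \(k\leq n\), the group \(G\) has finitely many Nielsen classes
of generating \(k\)-tuples.
\item The words \(r'\in F_n\) with
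\(F_n/\langle\!\langle r'\rangle\!\rangle\cong G\) form finitely many
\(\Aut(F_n)\)-orbits.
\item The automorphisms of \(G\) induced by automorphisms of \(F_n\) form a
subgroup of finite index in \(\Aut(G)\).
\end{enumerate}
\end{Answer}

\subsection{Solution}

We need two recent results, which are used nowhere else in this paper. The
first is also proved in \cite{KM26}.

\begin{theorem}[\cite{OAI26a,OAI26b}]
\label{thm:special}
A finitely generated one-relator group without Baumslag--Solitar subgroups is
hyperbolic. A hyperbolic one-relator group is virtually compact special.
\end{theorem}

\begin{proof}[Proof of Answer~\ref{ans:magnus}]
We may assume that \(G\) is infinite. By Theorem~\ref{thm:special}, it is
hyperbolic and virtually compact special. Hence it is residually finite, and
therefore sofic. It satisfies \eqref{eq:Z} by \cite{JL20}. For the given
generators, \(B\) is the closed span of the translates of one cycle, so
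\(\dim B\leq1\). By \eqref{eq:dim}, \(n\leq\bb(G)+2\). Thus (i) follows from
Answer~\ref{ans:nielsen}.

Each word \(r'\) in (ii) normally generates the kernel of an epimorphism
\(F_n\to G\). By (i), these kernels form finitely many \(\Aut(F_n)\)-orbits.
Magnus proved that two elements of a free group with the same normal closure
are conjugate up to inversion \cite{MKS76}. This gives~(ii).

Finally, \(\Aut(G)\) acts on the finite set of Nielsen classes of generating
\(n\)-tuples. The stabilizer of the class of the given generators consists of
the automorphisms induced from \(F_n\). This gives~(iii).
\end{proof}

We do not determine which one-relator groups with Baumslag--Solitar subgroups
have finitely many one-relator presentations. We also do not know whether
soficity can be removed from Answer~\ref{ans:qc}.

\begin{thebibliography}{OAI26b}
\small

\bibitem[AJ22]{AJ22}
Y.~Antol\'in and A.~Jaikin-Zapirain,
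\emph{The Hanna Neumann conjecture for surface groups},
Compos. Math. \textbf{158} (2022), 1850--1877.

\bibitem[B76]{Bru76}
A.~M. Brunner,
\emph{A group with an infinite number of Nielsen inequivalent one-relator
presentations}, J. Algebra \textbf{42} (1976), 81--84.

\bibitem[BH99]{BH99}
M.~R. Bridson and A.~Haefliger,
\emph{Metric Spaces of Non-Positive Curvature}, Springer, Berlin, 1999.

\bibitem[D91]{Del91}
T.~Delzant,
\emph{Sous-groupes \`a deux g\'en\'erateurs des groupes hyperboliques},
in \emph{Group Theory from a Geometrical Viewpoint}, World Scientific, 1991,
177--189.

\bibitem[ES05]{ES05}
G.~Elek and E.~Szab\'o,
\emph{Hyperlinearity, essentially free actions and \(L^2\)-invariants. The
sofic property}, Math. Ann. \textbf{332} (2005), 421--441.

\bibitem[GH90]{GH90}
\'E.~Ghys and P.~de la Harpe (eds.),
\emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov},
Birkh\"auser, Boston, 1990.

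\bibitem[IS26]{IS26}
V.~Ionin and A.~Semidetnov,
\emph{On some more problems from the Kourovka Notebook},
arXiv:2608.29219, 2026.

\bibitem[J24]{JZ24}
A.~Jaikin-Zapirain,
\emph{Free groups are \(L^2\)-subgroup rigid}, arXiv:2403.09515, 2024.

\bibitem[JL20]{JL20}
A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez,
\emph{The strong Atiyah and L\"uck approximation conjectures for one-relator
groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

\bibitem[KL23]{KL23}
D.~Kielak and M.~Linton,
\emph{Virtually free-by-cyclic groups}, arXiv:2302.11500, 2023.

\bibitem[KM26]{KM26}
O.~Kharlampovich and A.~Miasnikov,
\emph{Relative hyperbolicity of one-relator groups and their Baumslag--Solitar
subgroups}, arXiv:2612.24512, 2026.

\bibitem[KW04]{KW04}
I.~Kapovich and R.~Weidmann,
\emph{Freely indecomposable groups acting on hyperbolic spaces},
Internat. J. Algebra Comput. \textbf{14} (2004), 115--171.

\bibitem[KW05]{KW05}
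I.~Kapovich and R.~Weidmann,
\emph{Kleinian groups and the rank problem},
Geom. Topol. \textbf{9} (2005), 375--402.

\bibitem[L02]{Luck02}
W.~L\"uck,
\emph{\(L^2\)-Invariants: Theory and Applications to Geometry and
\(K\)-Theory}, Springer, Berlin, 2002.

\bibitem[L22]{Lin22}
M.~Linton,
\emph{Hyperbolic one-relator groups}, arXiv:2211.04371, 2022.

\bibitem[L25]{Lin25}
M.~Linton,
\emph{The geometry of subgroups of mapping tori of free groups},
arXiv:2510.03145, 2025.

\bibitem[LNB25]{LNB25}
M.~Linton and C.-F. Nyberg-Brodda,
\emph{The theory of one-relator groups: history and recent progress},
arXiv:2501.18306, 2025.

\bibitem[MKS76]{MKS76}
W.~Magnus, A.~Karrass, and D.~Solitar,
\emph{Combinatorial Group Theory}, 2nd ed., Dover, New York, 1976.

\bibitem[OAI26a]{OAI26a}
OpenAI,
\emph{Baumslag--Solitar-free one-relator groups are hyperbolic},
preprint, September 2026. \url{https://github.com/openai/math}

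\bibitem[OAI26b]{OAI26b}
OpenAI,
\emph{Virtual compact specialness of hyperbolic one-relator groups},
preprint, September 2026. \url{https://github.com/openai/math}

\bibitem[PT11]{PT11}
J.~Peterson and A.~Thom,
\emph{Group cocycles and the ring of affiliated operators},
Invent. Math. \textbf{185} (2011), 561--592.

\bibitem[S08]{Sou08}
J.~Souto,
\emph{The rank of the fundamental group of certain hyperbolic \(3\)-manifolds
fibering over the circle}, Geom. Topol. Monogr. \textbf{14} (2008), 505--518.

\bibitem[S14]{Sch14}
K.~Schreve,
\emph{The strong Atiyah conjecture for virtually cocompact special groups},
Math. Ann. \textbf{359} (2014), 629--636.

\bibitem[W04]{Wil04}
J.~S. Wilson,
\emph{On growth of groups with few relators},
Bull. London Math. Soc. \textbf{36} (2004), 1--2.

\end{thebibliography}
\end{document}
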